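\documentclass[11pt]{amsart}
\usepackage{latexsym, amssymb, amsmath}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cro{{\rm cr}}
\def\re{{\rm Re}\,}
\def\im{{\rm Im}\,}
\def\eps{\varepsilon}

\title{The Hopf link and the energy of knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the standard Hopf link has the least M\"obius energy among all nontrivial knots and links, with any number of components. The essential new case is that of knots, where we more than double the lower bound found by Freedman, He and Wang in 1994. We also improve their crossing number inequality, and reduce the search for the nontrivial knot of least energy to knots with at most six crossings.
\end{abstract}

\maketitle

\section{Introduction}

A {\it link} $\gamma=(\gamma_1,\dots,\gamma_m)$ is a collection of $m\geq 1$ disjoint, smoothly embedded closed curves in $\R^3$. It is a {\it knot} if $m=1$. We parametrize the curves by arc length and write $d(s,t)$ for the distance along a curve. The {\it M\"obius energy}, introduced for knots by O'Hara \cite{ohara}, is
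$$
E(\gamma)=\sum_{i}\iint\left(\frac{1}{|\gamma_i(s)-\gamma_i(t)|^2}-\frac{1}{d(s,t)^2}\right)ds\,dt+\sum_{i\neq j}E(\gamma_i,\gamma_j),
$$
where
$$
E(\gamma_i,\gamma_j)=\iint\frac{ds\,dt}{|\gamma_i(s)-\gamma_j(t)|^2}
$$
is the {\it cross energy}. The same formulas make sense in $\R^4$, and they are conformally invariant \cite{fhw,kim-kusner}. We can therefore work in $S^3$ whenever convenient.

Freedman, He and Wang \cite{fhw} proved that every knot has $E\geq 4$, the value for a round circle, and more precisely that
\begin{equation}\label{fhw}
E(\gamma)\geq 2\pi\,\cro(\gamma)+4,
\end{equation}
where $\cro(\gamma)$ is the crossing number of the knot type. Hence a nontrivial knot has energy at least $6\pi+4\approx 22.85$. They also conjectured that the optimal way of linking two curves is the {\it standard Hopf link}, formed by two great circles of $S^3$ in orthogonal planes. Its energy is
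$$
8+4\pi^2\approx 47.48.
$$
The conjecture was proved by Agol, Marques and Neves, using min-max theory and earlier work of He \cite{he}:

\subsection*{Theorem (\cite{amn})}{\em A non-split $2$-component link satisfies $E(\gamma_1,\gamma_2)\geq 2\pi^2$, with equality only for conformal images of the standard Hopf link.}

\medskip

Recently Li and Li \cite{li-li} showed that $2\pi^2$ is an isolated critical value of the cross energy. These results concern the interaction of two distinct curves. They leave open whether a single curve can be knotted with less energy than it takes to link two, and \eqref{fhw} only gives about half of the bound needed to exclude this. We show that it cannot.

\subsection{Main Theorem}{\em Let $\gamma$ be a nontrivial knot or link in $\R^3$, with any number of components. Then $E(\gamma)\geq 8+4\pi^2$.

Equality holds if and only if $\gamma$ is a conformal image of the standard Hopf link.}

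\medskip

Along the way we improve both constants in \eqref{fhw}.

\subsection{Theorem}\label{crossing.theorem}{\em Every nontrivial knot satisfies
$$
E(\gamma)\geq \frac{4\pi}{\sqrt3}\,\cro(\gamma)+7\pi^2-18\pi+12>7.255\,\cro(\gamma)+24.53.
$$}

\subsection{Corollary}\label{six}{\em The infimum of $E$ over all nontrivial knots equals its infimum over nontrivial knots with at most six crossings.}

\medskip

Inequality \eqref{fhw} gives this with eleven crossings in place of six.

\subsection{Remark} Our results fall short of identifying the optimal knot. It is expected to be the symmetric trefoil of Kim and Kusner \cite{kim-kusner,kusner-sullivan}, whose energy is about $74.41$. The lower bound we prove for trefoils is $47.55$, which is enough for the Main Theorem but should be far from sharp.

In our definition of $E$ the cross energies are summed over ordered pairs. If each pair is counted only once, as in \cite{fhw}, the Main Theorem holds with $8+2\pi^2$ in place of $8+4\pi^2$, by the same proof.

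\medskip

Here is an outline of the argument. We first show that a nontrivial knot in $S^3$ has a conformal image that meets every great sphere and has length at least $4\pi$, the length of the Hopf link. In this position we bound the integrand $|\gamma(s)-\gamma(t)|^{-2}$ from below, pointwise, by the sum of
\begin{itemize}
\item a multiple of the density of crossings;
\item a positive definite kernel, whose integral is quadratic in the length;
\item a total derivative;
\item a term that records that the curve travels from each of its points to the corresponding equator and back.
\end{itemize}
The last two terms absorb the divergence on the diagonal. One choice of the four terms gives Theorem \ref{crossing.theorem}, which covers every knot with at least four crossings. A second choice, which sees the signs of the crossings, covers the trefoil.

Several ingredients come from earlier work. Section \ref{position} adapts the cutting argument in the second hull theorem of Cantarella, Kuperberg, Kusner and Sullivan \cite{ckks} to knots on convex hypersurfaces of $\R^4$. Crossings are averaged over projections as in \cite{freedman-he,fhw}, and the kernel that appears is that of the linking integral of $S^3$ \cite{deturck-gluck}. The total derivative generalizes the one behind the cosine formula of Doyle and Schramm (see \cite{kusner-sullivan}). Positive definite kernels are used as in the linear programming bounds for point energies \cite{cohn-kumar}.

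\section{Conformal position}\label{position}

In this section we find a good conformal image of a nontrivial knot $\gamma\subset S^3$. We regard $S^3$ as the boundary of the open unit ball $B^4$. An affine hyperplane of $\R^4$ is called {\it thin} if it, and every hyperplane close enough to it, meets $\gamma$ in at most two points.

\subsection{Lemma}\label{thin}{\em If every point of $\overline B^4$ lies on a thin hyperplane, then $\gamma$ is a trivial knot.}

\begin{proof}
We consider pairs $(C,K)$, where $C$ is a convex body cut out of $\overline B^4$ by finitely many half-spaces, and $K\subset\partial C$ is a simple closed curve made of finitely many arcs of $\gamma$ and line segments. Since $\partial C$ is a $3$-sphere, $K$ has a knot type. We start with $(\overline B^4,\gamma)$ and suppose that $\gamma$ is nontrivial.

Let $H$ be a hyperplane that avoids the corners of $K$ and meets $K$ transversally in exactly two points. Let $\tau$ be the segment joining them, and $H^\pm$ the closed half-spaces bounded by $H$. The curves
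$$
K^\pm=(K\cap H^\pm)\cup\tau\subset\partial(C\cap H^\pm)
$$
form two new pairs. The set $C\cap H$ is a convex $3$-ball, and inside it $\tau$ is isotopic, with fixed endpoints, to an arc of its boundary. Hence $K$ is the connected sum of $K^+$ and $K^-$. If $K$ is nontrivial, so is one of them, and we call the passage to that pair a {\it cut}.

A cut keeps the curve in the convex hull of $K$. It also does not increase the number of intersections with any hyperplane that does not contain $\tau$, because such a hyperplane can meet the interior of $\tau$ only if it meets the interior of the arc that was removed.

Call a closed slab between two parallel hyperplanes thin if all the hyperplanes it contains are thin. By hypothesis and compactness, there are thin slabs $S_1,\dots,S_N$ whose open middle halves cover $\overline B^4$. For each slab in turn we take a generic hyperplane in each of its two outer quarters. Each of these meets the current curve transversally in zero or two points, and in the second case we cut along it.

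We end with a pair $(C,K)$ in which $K$ is nontrivial and lies on one side of each of the $2N$ hyperplanes. Any given point of $K$ is in the middle half of some $S_i$, and therefore $K\subset S_i$.

Let $\ell$ be a linear function whose level sets are nearly parallel to the faces of $S_i$. We choose it generically, so that it is nonconstant on every segment used above and has a unique maximum and a unique minimum on $C$. Every level set of $\ell$ that meets $K$ is then thin, so it meets $K$ in at most two points. Thus $K$ consists of two arcs on which $\ell$ is strictly monotone. The level sets of $\ell$ sweep out $\partial C$ by $2$-spheres, so $K$ is a one-bridge knot. It is therefore trivial, which is a contradiction.
\end{proof}

\subsection{Definition} A knot in $S^3$ is {\it centered} if it meets every great sphere and has length at least $4\pi$.

\subsection{Proposition}\label{centered}{\em Every nontrivial knot has a centered conformal image.}

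\begin{proof}
The tangent hyperplane to $S^3$ at any point $P$ is thin. This is clear if $P\notin\gamma$. If $P\in\gamma$, it holds because $\langle\gamma,P\rangle$ attains its maximum at a single point, where its second derivative is $-1$.

By Lemma \ref{thin}, some point $P\in B^4$ lies on no thin hyperplane. A hyperplane transversal to $\gamma$ meets it in an even number of points, and is thin if this number is at most two. So every hyperplane through $P$ that is transversal to $\gamma$ meets it in at least four points.

The conformal maps of $S^3$ extend to projective maps of $\overline B^4$ which act transitively on $B^4$. We may thus assume that $P=0$. Then almost every great sphere meets $\gamma$ in at least four points, and by compactness every great sphere meets $\gamma$. By Crofton's formula the mean number of intersections is ${\rm length}(\gamma)/\pi$, and the result follows.
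\end{proof}

\section{Integral formulas}

We now reduce lower bounds for the energy to pointwise inequalities. Let $\gamma:\R/L\Z\to S^3$ be a knot parametrized by arc length. Given $(s,t)$, we put $x=\gamma(s)$, $y=\gamma(t)$ and
$$
u=\langle x,y\rangle=\cos\alpha,\qquad \rho=\frac{1}{|x-y|^2}=\frac{1}{2(1-u)}.
$$
Outside a set of measure zero we have $0<\alpha<\pi$. In that case $x$ and $y$ span a plane $\Pi$, and we can write
$$
y=\cos\alpha\,x+\sin\alpha\,e,\qquad e'=-\sin\alpha\,x+\cos\alpha\,e,
$$
with $e\in\Pi$ a unit vector orthogonal to $x$. We decompose
$$
\gamma'(s)=a\,e+v,\qquad \gamma'(t)=b\,e'+w,\qquad v,w\in\Pi^\perp,
$$
and define
$$
\zeta=\langle v,w\rangle+i\det(x,e,v,w),\qquad c=\frac{|a|+|b|}{2}\in[0,1].
$$
Since $|\zeta|^2=|v|^2|w|^2=(1-a^2)(1-b^2)$, we have
\begin{equation}\label{basic}
|ab|\leq c^2,\qquad |\zeta|\leq 1-c^2.
\end{equation}
The derivatives of $u$ are
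\begin{equation}\label{derivatives}
u_s=a\sin\alpha,\qquad u_t=-b\sin\alpha,\qquad u_{st}=u\,ab+\re\zeta.
\end{equation}
Finally we set
$$
h=\frac{\sin\alpha+(\pi-\alpha)\cos\alpha}{\sin^2\alpha},\qquad \sigma=ab+\cos\alpha\,\re\zeta-\sin\alpha\,\im\zeta,
$$
and we write $r_+=\max\{r,0\}$.

\subsection{Lemma}\label{crossings}{\em The following hold:
\begin{itemize}
\item[(i)] $\iint h\,|\im\zeta|\,ds\,dt\geq 4\pi^2\,\cro(\gamma)$.
\item[(ii)] If $\gamma$ is a trefoil, then either $\gamma$ or its mirror image satisfies
$$\iint h\,(\im\zeta)_+\,ds\,dt\geq 12\pi^2.$$
\end{itemize}}

\begin{proof}
Given $o\in S^3$, project $S^3\setminus\{\pm o\}$ onto the equator of $o$ along meridians. A crossing of the projected curve corresponds to a pair $(s,t)$ for which $o,x,y,-o$ lie in this order on a meridian. This means that $o=\Psi(s,t,r)$ for some $0<r<\pi-\alpha$, where
$$
\Psi(s,t,r)=\cos r\,x-\sin r\,e=\frac{\sin(r+\alpha)\,x-\sin r\,y}{\sin\alpha}.
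$$
For almost every $o$ the projected curve is immersed and its crossings are transversal. After a small perturbation that removes triple points, it is a diagram of $\gamma$.

The vector $\partial_r\Psi$ is a unit vector of $\Pi$, and the components of $\partial_s\Psi$ and $\partial_t\Psi$ in $\Pi^\perp$ are $\frac{\sin(r+\alpha)}{\sin\alpha}v$ and $-\frac{\sin r}{\sin\alpha}w$. Hence
$$
|{\rm Jac}\,\Psi|=\frac{\sin r\,\sin(r+\alpha)}{\sin^2\alpha}|\im\zeta|,\qquad \int_0^{\pi-\alpha}|{\rm Jac}\,\Psi|\,dr=\frac h2\,|\im\zeta|.
$$
As $S^3$ has volume $2\pi^2$, the area formula shows that $\iint h|\im\zeta|$ is $4\pi^2$ times the mean number of crossings. This proves (i).

At a crossing, $e$ is the viewing direction and $v,w$ are the projected tangents of the upper and lower strands. So, for one of the two orientations of $S^3$, the sign of the crossing is the sign of $\im\zeta$. It follows that $\iint h(\im\zeta)_+$ is $4\pi^2$ times the mean number of positive crossings.

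Every diagram of the right-handed trefoil has at least three positive crossings. Indeed, the Khovanov complex of a diagram with $n_+$ positive crossings vanishes in homological degrees greater than $n_+$, while the Khovanov homology of this knot is nonzero in degree three \cite{bar-natan,khovanov}. This proves (ii).
\end{proof}

\subsection{Lemma}\label{kernel}{\em Let $\kappa=\frac12-\frac1\pi$. Then
\begin{itemize}
\item[(i)] $0\leq h\leq \pi(\rho-\kappa)=\dfrac{1+(\frac\pi2-1)u}{1-u}$ for $-1<u<1$;
\item[(ii)] $h\leq\left(1+\dfrac\pi2u+\dfrac{2u^2}{1-u}\right)\sin\alpha$ for $-1<u\leq0$.
\end{itemize}}

\begin{proof}
The previous proof shows that $h\geq0$. We have
$$(1-u^2)h=\frac\pi2u+N(u),\qquad N(u)=\sqrt{1-u^2}+u\arcsin u.$$
Since $N''=(1-u^2)^{-1/2}$, the function $N$ is a power series in $u^2$ with nonnegative coefficients. From $N(0)=1$ and $N(1)=\pi/2$ we get $N\leq 1+(\frac\pi2-1)u^2$, and (i) follows.

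For (ii), put $z=-u$. Then $h\sin\alpha=1-z\Phi(z)$, where
$$
\Phi(z)=\frac{\arccos z}{\sqrt{1-z^2}}=\int_0^\infty\frac{dr}{\cosh r+z}.
$$
The function
$$
\frac{\Phi(z)-\frac\pi2+z}{z^2}=\int_0^\infty\frac{dr}{\cosh^2r\,(\cosh r+z)}
$$
is decreasing and equals $2-\frac\pi2$ at $z=1$. Therefore
$$
h\sin\alpha\leq 1-\frac\pi2z+z^2-\left(2-\frac\pi2\right)z^3=(1-z^2)\left(1-\frac\pi2z+\frac{2z^2}{1+z}\right).
$$
\end{proof}

\subsection{Lemma}\label{positive}{\em The integrals of $u$, $\sigma$ and $u\sigma$ over $(\R/L\Z)^2$ are nonnegative, and the integral of $u^2$ is at least $L^2/4$.}

\begin{proof}
We have $\iint u=|\int\gamma|^2$ and $\iint u^2=|\int\gamma\otimes\gamma|^2$. The symmetric $4\times4$ matrix $\int\gamma\otimes\gamma$ has trace $L$, so its squared norm is at least $L^2/4$.

Let $\omega=\gamma\wedge\gamma'$ and $\xi=(\omega+*\omega)/\sqrt2$. By \eqref{derivatives},
\begin{align*}
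\langle\xi(s),\xi(t)\rangle&=u\,u_{st}-u_su_t+\det(x,\gamma'(s),y,\gamma'(t))\\
&=ab+u\,\re\zeta-\sin\alpha\,\im\zeta=\sigma.
\end{align*}
Hence $\iint\sigma=|\int\xi|^2$ and $\iint u\sigma=|\int\gamma\otimes\xi|^2$.
\end{proof}

\subsection{Definition} A pair of functions $B\in C^1([-1,1))$, $G\in C^0([-1,1))$ is {\it admissible} if
\begin{itemize}
\item $G\geq0$, and $G=0$ on $[-1,0]$;
\item $B/\rho$ and $G/\rho$ extend smoothly to $u=1$, where their sum is $1$.
\end{itemize}
To such a pair we associate the function $A=(1-u^2)B'-uB$ and the number
$$
I=\lim_{\eps\to0}\left(\frac1\eps-B(\cos\eps)\sin\eps-\int_\eps^{\pi/2}G(\cos\alpha)\,d\alpha\right).
$$

The limit exists because $\rho=\alpha^{-2}+O(1)$. To compute it we will use
\begin{equation}\label{rho.integral}
\int_\eps^{\pi/2}\rho\,d\alpha=\frac12\cot\frac\eps2-\frac12=\frac1\eps-\frac12+O(\eps).
\end{equation}

\subsection{Proposition}\label{criterion}{\em Let $(B,G)$ be admissible, and let
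$$p=p_0+p_1u+p_2u^2,\qquad k=k_0+k_1u,\qquad p_1,p_2,k_0,k_1\geq0.$$
Suppose that $\gamma$ meets every great sphere and that $F\geq0$ satisfies, almost everywhere,
\begin{equation}\label{pointwise}
F+p+k\sigma+A\,ab-B\,\re\zeta+G\,c\leq\rho.
\end{equation}
Then
$$
E(\gamma)\geq 4+\iint F\,ds\,dt+\left(p_0+\frac{p_2}4\right)L^2-2IL.
$$}

\begin{proof}
Let $U_\eps=\{(s,t):d(s,t)\geq\eps\}$. The integral of $d^{-2}$ over $U_\eps$ is $2L/\eps-4$, so
\begin{equation}\label{renormalized}
E(\gamma)=4+\lim_{\eps\to0}\left(\iint_{U_\eps}\rho-\frac{2L}\eps\right).
\end{equation}
We integrate \eqref{pointwise} over $U_\eps$ and examine each term.

By Lemma \ref{positive},
$$
\lim_{\eps\to0}\iint_{U_\eps}(p+k\sigma)\geq\left(p_0+\frac{p_2}4\right)L^2.
$$

By \eqref{derivatives}, $A\,ab-B\,\re\zeta=-\partial_t(B(u)\,u_s)$. At $t=s\pm\eps$ we have, uniformly in $s$,
$$
u=\cos\eps+O(\eps^4),\qquad u_s=\pm\sin\eps+O(\eps^3),\qquad B(u)=B(\cos\eps)+O(1).
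$$
Integrating in $t$ from $s+\eps$ to $s+L-\eps$, and then in $s$, we get
$$
\iint_{U_\eps}(A\,ab-B\,\re\zeta)=2L\,B(\cos\eps)\sin\eps+O(\eps).
$$

Finally, fix $s$. We have $\alpha\leq\eps$ at both ends of the interval $[s+\eps,s+L-\eps]$. In between, $\alpha$ reaches $\pi/2$, because $\gamma$ meets the great sphere orthogonal to $\gamma(s)$. Since $|\alpha_t|=|b|$ and $G\geq0$,
$$
\int_{s+\eps}^{s+L-\eps}G\,|b|\,dt\geq2\int_\eps^{\pi/2}G(\cos\alpha)\,d\alpha.
$$
The same holds with $|a|$ when the roles of $s$ and $t$ are exchanged. Hence
$$
\iint_{U_\eps}G\,c\geq 2L\int_\eps^{\pi/2}G(\cos\alpha)\,d\alpha.
$$
The result follows by inserting these estimates in \eqref{renormalized}.
\end{proof}

\section{Pointwise inequalities}

We apply Proposition \ref{criterion} twice. The first application counts all crossings.

\subsection{Proposition}\label{unsigned}{\em A centered knot satisfies
$$
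E(\gamma)\geq 7\pi^2-18\pi+12+\frac1{\sqrt3\,\pi}\iint h\,|\im\zeta|\,ds\,dt.
$$}

\begin{proof}
Put $z=1-u$ and $\mu=3\kappa+\frac14$, so that $\kappa=0.1816\ldots$ and $\mu=0.7950\ldots$. We choose $k=0$ and
\begin{align*}
F&=\frac{\rho-\kappa}{\sqrt3}|\im\zeta|, & p&=\frac{2\kappa}3+\frac{1+u}6+\frac{u^2}{12},\\
B&=\frac{\rho-\kappa}3, & G&=\frac23\,\rho\,u_+(1-\mu z).
\end{align*}
The pair $(B,G)$ is admissible, and $A=(\rho+\kappa u)/3>0$.

By the Cauchy--Schwarz inequality, $F-B\,\re\zeta\leq\frac23(\rho-\kappa)|\zeta|$. In view of \eqref{basic}, inequality \eqref{pointwise} will follow from
\begin{equation}\label{quadratic}
Gc\leq Dc^2+R,
\end{equation}
where
\begin{align*}
D&=\frac23(\rho-\kappa)-A=\frac\rho3\,\big(1-2\kappa z(3-z)\big),\\
R&=\rho-p-\frac23(\rho-\kappa)=\frac{\rho\,u^2}3\left(1-\frac z2\right).
\end{align*}
We have $R\geq0$, and $D>0$ because $2\kappa z(3-z)\leq 9\kappa/2<1$. This settles \eqref{quadratic} for $u\leq0$. For $u>0$ we have $0<z<1$ and
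$$
4DR-G^2=\frac49\rho^2u^2z^2\,(5\kappa-\mu^2-\kappa z)\geq0,
$$
since $4\kappa>0.72$ and $\mu^2<0.64$. Thus \eqref{quadratic} holds in this case too.

For $u\geq0$ we can write $G=\frac23(\rho-\frac12-\frac\mu2u)$. Moreover $B(\cos\eps)\sin\eps=\frac1{3\eps}+O(\eps)$. So \eqref{rho.integral} gives
$$
I=\frac23\left(\frac12+\frac\pi4+\frac\mu2\right)=\frac{11}{12}+\frac\pi6-\frac1\pi,\qquad p_0+\frac{p_2}4=\frac{25}{48}-\frac2{3\pi}.
$$
The function $(p_0+p_2/4)L^2-2IL$ is increasing for $L\geq4\pi$, and its value at $4\pi$ is $7\pi^2-18\pi+8$. We conclude by Proposition \ref{criterion} and Lemma \ref{kernel} (i).
\end{proof}

For a trefoil this gives only $46.3$, which is less than the energy of the Hopf link. We gain the difference by counting crossings of a single sign. This allows us to use the kernel $\sigma$, which is not invariant under reflections.

\subsection{Proposition}\label{signed}{\em A centered knot satisfies
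$$
E(\gamma)\geq 4+4.86\,\pi^2-8\pi+0.175\iint h\,(\im\zeta)_+\,ds\,dt.
$$}

\begin{proof}
We choose
$$
k=0.0875\left(1+\frac\pi2u\right),\qquad p=\frac{1+u}2+0.13\,u^2-k,
$$
for which $p_1,p_2,k_0,k_1>0$, and we set
$$
Z=\rho-p-k=\frac{u^2(0.37+0.13u)}{1-u}.
$$
For $u\leq0$ we take $B=G=0$, so that $A=0$. For $u\geq0$ we take $B=0.12u^3/(1-u)$, which gives
$$
A=\frac{u^2(0.36+0.12u-0.36u^2)}{1-u}\geq0,
$$
and
$$
G=Z-A=\frac{u^2(0.01+0.01u+0.36u^2)}{1-u}.
$$
This pair is admissible.

Let $\delta=0.175(\frac\pi2-1)=0.099889\ldots$ and
$$
q=2k(1-u)=0.175+\delta u-(0.175+\delta)u^2.
$$
We take $F=g\,(\im\zeta)_+$, where
$$
g=\left\{
\begin{array}{ll}
\left(2k+\dfrac{0.35\,u^2}{1-u}\right)\sin\alpha&\mbox{ if }u\leq0,\\[3mm]
\dfrac{0.175+\delta u}{1-u}=2k+\dfrac{(0.175+\delta)u^2}{1-u}&\mbox{ if }u\geq0.
\end{array}\right.
$$
By Lemma \ref{kernel}, $g\geq0.175\,h\geq0$. Clearly also $g\geq2k\sin\alpha$.

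The terms of \eqref{pointwise} that involve $\zeta$ are
$$
(ku-B)\,\re\zeta+g\,(\im\zeta)_+-k\sin\alpha\,\im\zeta.
$$
Since $(g-k\sin\alpha)^2\geq k^2\sin^2\alpha$, their sum is at most $S|\zeta|$, where $S\geq0$ is given by
\begin{equation}\label{S}
\begin{aligned}
S^2&=(ku-B)^2+(g-k\sin\alpha)^2\\
&=k^2-B(2ku-B)+g(g-2k\sin\alpha).
\end{aligned}
\end{equation}
By \eqref{basic}, it is therefore enough to prove that
\begin{equation}\label{goal}
|k+A|\,c^2+S(1-c^2)+Gc\leq k+Z.
\end{equation}

\medskip

{\it Case $u<0$.} Here $A=B=G=0$ and $S\geq|k|$, so we need $S\leq k+Z$. It suffices to show that
\begin{equation}\label{negative}
Z(Z+2k)\geq g(g-2k\sin\alpha).
\end{equation}
Indeed, \eqref{negative} says that $(k+Z)^2\geq S^2$. Since $Z>0$, it also implies $Z+2k\geq0$, and hence $k+Z\geq0$.

The difference of the two sides of \eqref{negative} is $u^2P_-/(1-u)^2$, where
$$
P_-=(0.37+0.13u)(q+0.37u^2+0.13u^3)-0.35(1-u^2)(q+0.35u^2).
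$$
Put $z=-u\in(0,1)$. Expanding, with coefficients rounded to two decimals,
$$
10^3P_-\approx3.5-24.75z+83.14z^2-95.43z^3+43.19z^4,
$$
where the constant term is exact. Hence
\begin{align*}
10^3P_-&\geq3.5-25z+83z^2-96z^3+43z^4\\
&=\frac1{10}(5-24z+20z^2)^2+(1-z)+5.4z^2+3z^4>0.
\end{align*}

\medskip

{\it Case $u\geq0$.} Now $k+A>0$ and $A+G=Z$. Using $c\leq c^2+\frac12(1-c^2)$, we see that \eqref{goal} follows from $S\leq k+M$, where
$$
M=Z-\frac G2=\frac{u^2n}{1-u},\qquad n=0.365+0.125u-0.18u^2>0.
$$
By \eqref{S}, this is equivalent to
\begin{equation}\label{positive.side}
M(M+2k)+B(2ku-B)\geq g(g-2k\sin\alpha).
\end{equation}
Since $1-\sin\alpha\leq\frac12u^2(1+u^2)$, the difference of the two sides of \eqref{positive.side} is at least $u^2P_+/(1-u)^2$, where
\begin{align*}
P_+={}&u^2n^2+q(n+0.12u^2)-0.0144u^4\\
&-(0.175+\delta u)\left(0.175+\delta+\frac q2(1+u^2)\right).
\end{align*}
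Expanding as before,
$$
10^3P_+\approx0.46+13.40u+38.63u^2+47.14u^3-94.62u^4-31.27u^5+32.40u^6.
$$
For $0\leq u\leq1$ this gives
\begin{align*}
10^3P_+&\geq u^3(98-95u-32u^2+32u^3)\\
&=u^3\big(3+(1-u)(95-32u^2)\big)\geq0.
\end{align*}
This completes the proof of \eqref{goal}, and so of \eqref{pointwise}.

\medskip

It remains to compute the constants. We have $A=-\frac d{d\alpha}(B\sin\alpha)$ and $B(0)=0$, so $B(\cos\eps)\sin\eps=\int_\eps^{\pi/2}A\,d\alpha$. Since $A+G=Z=\rho-\frac{1+u}2-0.13u^2$ for $u\geq0$, it follows from \eqref{rho.integral} that
$$
I=\lim_{\eps\to0}\left(\frac1\eps-\int_\eps^{\pi/2}Z\,d\alpha\right)=1+0.2825\,\pi.
$$
Also $p_0+p_2/4=0.445$. The function $0.445L^2-2IL$ is increasing for $L\geq4\pi$, and its value at $4\pi$ is $4.86\,\pi^2-8\pi$. We conclude by Proposition \ref{criterion}.
\end{proof}

\section{Proof of the Main Theorem}

Let $\gamma$ be a nontrivial knot. By Proposition \ref{centered} and conformal invariance, we may assume that it is centered. Proposition \ref{unsigned} and Lemma \ref{crossings} (i) then prove Theorem \ref{crossing.theorem}.

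\subsection{Lemma}\label{knots}{\em Every nontrivial knot satisfies $E(\gamma)>47.55>8+4\pi^2$.}

\begin{proof}
If $\cro(\gamma)\geq4$, Theorem \ref{crossing.theorem} gives $E(\gamma)>53$. Otherwise $\gamma$ is a trefoil. Reflections preserve both the energy and the property of being centered, so we may assume that the inequality of Lemma \ref{crossings} (ii) holds for $\gamma$. Proposition \ref{signed} yields
$$
E(\gamma)\geq4+6.96\,\pi^2-8\pi=47.559\ldots,
$$
whereas $8+4\pi^2=47.478\ldots$.
\end{proof}

\subsection{Lemma}\label{three}{\em A non-split link with $m\geq3$ components satisfies $E(\gamma)\geq12+16\pi>8+4\pi^2$.}

\begin{proof}
Consider a diagram of $\gamma$ on the $2$-sphere, and join two components by an edge if their projections cross. The resulting graph is connected because $\gamma$ is non-split, so it has at least two edges. Two closed curves on a sphere cross an even number of times. Hence there are at least four crossings between distinct components.

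The computation in the proof of Lemma \ref{crossings} applies without change when $x$ and $y$ lie on different curves. Since $h|\im\zeta|\leq\pi\rho$ by Lemma \ref{kernel} (i), it shows that $\sum_{i\neq j}E(\gamma_i,\gamma_j)$ is at least $4\pi$ times the mean number of such crossings. This sum is therefore at least $16\pi$. In addition, each component has energy at least $4$.
\end{proof}

Now let $\gamma$ be any nontrivial knot or link. Its energy is strictly larger than that of each proper sublink. If some component is knotted, then $E(\gamma)>8+4\pi^2$ by Lemma \ref{knots}.

If all components are unknotted, then $\gamma$ has a non-split sublink with at least two components, since otherwise it would be trivial. If this sublink has three or more components, Lemma \ref{three} gives $E(\gamma)>8+4\pi^2$. If it has two, say $\gamma_1$ and $\gamma_2$, the theorem of Agol, Marques and Neves gives
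$$
E(\gamma)\geq E(\gamma_1)+E(\gamma_2)+2E(\gamma_1,\gamma_2)\geq8+4\pi^2.
$$
Equality forces $\gamma=(\gamma_1,\gamma_2)$ and $E(\gamma_1,\gamma_2)=2\pi^2$. By the same theorem, $\gamma$ is then a conformal image of the standard Hopf link. This proves the Main Theorem.

\medskip

It remains to prove Corollary \ref{six}. Consider the trefoil
$$\gamma_0(\theta)=\frac1{\sqrt5}\,(2e^{2i\theta},e^{3i\theta})\in S^3,$$
which belongs to the family studied in \cite{kim-kusner}. It has constant speed $\sqrt5$, and
$$
|\gamma_0(\theta+r)-\gamma_0(\theta)|^2=\frac45\sin^2\left(\frac r2\right)(3+2\cos r)^2.
$$
We apply \eqref{renormalized} to $\gamma_0$ and to the round circle, which has energy $4$, and subtract. The result is
$$
E(\gamma_0)=4+2\pi\int_{-\pi}^{\pi}\frac{8+2\cos r}{(3+2\cos r)^2}\,dr=4+\frac{16\pi^2}{\sqrt5}<74.7.
$$
By Theorem \ref{crossing.theorem}, every knot with crossing number at least seven has energy greater than $75.3$, and the corollary follows.

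\end{document}
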